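\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,theorem}
\theorembodyfont{\rmfamily}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{defn}[lemma]{Definition}
\newtheorem{rem}[lemma]{Remark}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{question}[lemma]{Question}
\newcommand{\pf}{\noindent\textbf{Proof.} }
\newcommand{\qua}{\nopagebreak\hspace*{\fill}$\Box$\medskip}
\newcommand{\asdim}{\operatorname{asdim}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\bary}{\operatorname{bar}}
\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\RRR}{\mathbb{R}}
\newcommand{\ZZZ}{\mathbb{Z}}
\numberwithin{equation}{section}

\title{The asymptotic dimension of a $\CAT(0)$-space\\ is determined at a single scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
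\maketitle

\begin{abstract}
We prove that a $\CAT(0)$-space has asymptotic dimension at most $n$ if and only if it has nicely $n$-covered spheres, and also if and only if it has a single uniformly bounded cover with positive Lebesgue number and multiplicity at most $n+1$. This extends a theorem of Grave from curvature $\kappa<0$ to $\kappa=0$ and supplies its converse. Neither bounded geometry nor local compactness is assumed, and the covers we obtain have polynomial mesh.

\medskip
It follows that an $n$-dimensional $\CAT(0)$-complex with finitely many shapes, locally finite or not, has asymptotic dimension at most $n$.

\medskip
We also prove that the asymptotic dimension of an $n$-dimensional Hadamard manifold is $n$ or $\infty$, and that one scale decides which.
\end{abstract}

\section{Spaces with a good cover}

A cover has Lebesgue number at least $L$ if each open ball of radius $L$ lies in one of its members. The inequality $\asdim X\le n$ says that for every $L$ there is such a cover with finite mesh and multiplicity at most $n+1$.

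\begin{defn}
A cover is \emph{good} if its multiplicity and its mesh are finite and its Lebesgue number is positive.
\end{defn}

\begin{defn}[\cite{Gr}]
A metric space has \emph{nicely $n$-covered spheres} about $x_0$ if, for some $\rho>0$, the spheres $S_{k\rho}(x_0)$, $k\in\mathbb N$, with the restricted metric have covers of multiplicity at most $n$, with a common positive lower bound on the Lebesgue numbers and a common upper bound on the meshes.
\end{defn}

\begin{thm}\label{main}
Let $X$ be a $\CAT(0)$-space and $n\ge1$. The following are equivalent.
\begin{enumerate}
\item[(a)] $\asdim X\le n$.
\item[(b)] $X$ has a good cover of multiplicity at most $n+1$.
\item[(c)] $X$ has nicely $n$-covered spheres about some (equivalently, every) point.
\item[(d)] There is $C$ such that for each $L\ge1$ the space $X$ has a cover of multiplicity at most $n+1$, Lebesgue number at least $L$ and mesh at most $CL^{B}$. Here $B$ depends only on $n$.
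\end{enumerate}
\end{thm}

\begin{rem}
For $\CAT(\kappa)$-spaces with $\kappa<0$, the implication (c)$\Rightarrow$(a) is Theorem~6.5 of \cite{Gr}. Its proof uses the exponential contraction of radial projections, which is lost at $\kappa=0$. In nonpositive curvature, finite asymptotic dimension was known for special classes: finite-dimensional cube complexes \cite{Wr}, buildings \cite{DS}, homogeneous Hadamard manifolds \cite{LS}, $3$-manifolds \cite{JL,PS}, and the systolic complexes of \cite{BCGO}, where the case of $\CAT(0)$-groups is listed as open. Property~A, which is weaker, was recently proved for $\CAT(0)$-groups in \cite{PA}. Finite covering dimension is no substitute for a good cover; compare \cite{Ko,Sta}.
\end{rem}

Sections \ref{secflat} and \ref{secfin} show that a good cover forces finite asymptotic dimension. Section~\ref{seclow} brings the multiplicity down to its optimal value. Several ideas are borrowed. The search for Euclidean structure is guided by the flats of Adams and Ballmann \cite{AB}. The repeated slicing by distance functions is modelled on \cite{KPR}, and the union argument is that of \cite{BD}. Bounded cochains were introduced into this subject by Dranishnikov \cite{Dr}.

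\section{Some basics in $\CAT(0)$ geometry}\label{secbasic}

A good cover of a dense subset extends to its closure with the same multiplicity and half the Lebesgue number. Condition (c) also passes to the completion, if we pull the cover of each sphere back radially to the next one. So we assume that $X$ is complete. The following facts can be found in \cite{BH,Stu}.

\begin{enumerate}
\item[(G1)] The homothety of ratio $t\in[0,1]$ about $o$, defined along the geodesics from $o$, is $t$-Lipschitz, and the distance between the images of two points is nondecreasing in $t$. Moving all points a fixed distance towards $o$ (stopping at $o$) is $1$-Lipschitz. So is the projection onto a closed convex set.
\item[(G2)] The midpoint $c$ of $[x,y]$ satisfies $d(c,w)^2\le\frac12d(x,w)^2+\frac12d(y,w)^2-\frac14d(x,y)^2$. If $F$ is convex and Lipschitz, then $G=F+d(\cdot,p)^2$ has a unique minimiser $z$, and $G(q)\ge G(z)+d(q,z)^2$ for all $q$.
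\item[(G3)] $d(z,p')^2+d(z',p)^2-d(z,p)^2-d(z',p')^2\le2\,d(z,z')\,d(p,p')$.
\item[(G4)] A finitely supported probability measure $\nu$ has a barycentre $\bary\nu$, the minimiser of $\int d(\cdot,w)^2d\nu(w)$. Jensen's inequality holds for it. If each point of $\supp\nu$ is within $r$ of each point of $\supp\nu'$, then $d(\bary\nu,\bary\nu')\le\frac r2\|\nu-\nu'\|_1$.
\end{enumerate}

All measures will be finitely supported probability measures. We write $q\prec\nu$ if $h(q)\le\int h\,d\nu$ for all continuous convex functions $h$. Thus $\bary\nu\prec\nu$. The closed convex hull of a finite set $A$ consists exactly of the points $q$ with $q\prec\nu$ for some $\nu$ on $A$. Indeed, these points form a closed convex set containing $A$, and for the converse we take $h$ to be the distance to the hull.

\begin{defn}
A partition is \emph{$(N,R)$-sparse} if each set of diameter at most $R$ meets at most $N$ classes.
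\end{defn}

If the classes of an $(N,R)$-sparse partition are subdivided by $(N',R)$-sparse partitions, the result is $(NN',R)$-sparse.

Until the end of Section~\ref{secfin} we fix an open good cover $\mathcal U$ of $X$ with multiplicity at most $m$. After rescaling, its mesh is at most $1$ and its Lebesgue number is at least $\lambda\in(0,1]$. The letter $K$ stands for constants depending only on $m$ and $\lambda$, and $R$ is always an integer which is large in terms of $m$ and $\lambda$. Assigning to each point a member of $\mathcal U$ that contains its $\lambda$-ball gives an $(m,\lambda/2)$-sparse partition $\mathcal P$ of $X$ with mesh at most $1$.

\begin{lemma}\label{cube}
For every continuous map $q\colon[0,\ell]^m\to X$ there are points $\tau,\tau'$ on opposite faces with $d(q(\tau),q(\tau'))\le1$.
\end{lemma}
\pf
By Lebesgue's covering theorem, an open cover of the $m$-cube with multiplicity at most $m$ has a member meeting two opposite faces. Apply this to $q^{-1}(\mathcal U)$.
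\qua

A map $\Theta$ from a closed convex set $C\subseteq X$ to a Hilbert space is called \emph{$\eta$-affine} if $\|\Theta(q)-\int\Theta\,d\nu\|\le\eta$ whenever $\nu$ is a measure on $C$ and $q\prec\nu$.

\begin{lemma}\label{findim}
If $\Theta$ is $m$-Lipschitz and $m$-affine and $A\subseteq C$ is finite, then $\Theta(A)$ lies within $3m^2$ of an affine subspace of dimension less than $m$.
\end{lemma}
\pf
Choose $z_0,\dots,z_m\in A$ such that the simplex with vertices $\Theta(z_i)$ has maximal volume. We may assume that this volume is positive. Apply Lemma~\ref{cube} to $t\mapsto\bary\big((1-\sum t_i)\delta_{z_0}+\sum t_i\delta_{z_i}\big)$ on $[0,1/m]^m$. We get $t,t'$ and $i$ with $|t_i-t_i'|=1/m$ and $\|\sum_l(t_l-t_l')(\Theta z_l-\Theta z_0)\|\le3m$. So $\Theta(z_i)$ is within $3m^2$ of the affine span of the other vertices. By maximality, so is every point of $\Theta(A)$.
\qua

\section{Locally Euclidean models}\label{secflat}

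Let $Z\subseteq X$ be finite. An \emph{$\ell^2$-partition} of $Z$ assigns to each $x\in Z$ a nonnegative unit vector $\xi_x\in\ell^2(\Omega)$, where $\Omega$ is finite. Its \emph{cells} are the sets $A_\omega=\{x\mid\xi_x(\omega)\ne0\}$, and empty cells are discarded. Note that $\|\xi_x^2-\xi_y^2\|_1\le2\|\xi_x-\xi_y\|$. Given an $\ell^2$-partition $\zeta^\omega$ of each cell, we can refine $\xi$ to $\xi'_x(\omega,v)=\xi_x(\omega)\zeta^\omega_x(v)$. Expanding the inner products gives
\begin{equation}\label{refine}
\|\xi'_x-\xi'_y\|^2=\|\xi_x-\xi_y\|^2+\sum_\omega\xi_x(\omega)\xi_y(\omega)\|\zeta^\omega_x-\zeta^\omega_y\|^2 .
\end{equation}
The next lemma is a quantitative form of property~A; compare \cite{PA} for $\CAT(0)$-groups. The errors add up in squares, as in Kakutani's theorem on product measures.

\begin{lemma}\label{propA}
For $0<\varepsilon\le1$ there is an $\varepsilon$-Lipschitz $\ell^2$-partition of $Z$ whose cells have diameter at most $K/\varepsilon^2$.
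\end{lemma}
\pf
Normalising the vector $(\min\{\lambda,d(x,X\setminus U)\})_{U\in\mathcal U}$ gives a $K$-Lipschitz map $\zeta$ from $X$ to the unit sphere of $\ell^2(\mathcal U)$. Suppose that each cell $A_\omega$ of an $\ell^2$-partition lies within distance $k\ge2$ of a point $c_\omega$. Let $h_\omega$ be the homothety of ratio $2/k$ about $c_\omega$, and refine by $\zeta\circ h_\omega$. A point $x$ of the new cell $(\omega,U)$ has $h_\omega(x)\in U$, so it is within $k-1$ of any point of $U$. By (\ref{refine}), the squared Lipschitz constant grows by at most $K/k^2$. Start with a single cell and a large $k$, and stop at radius $k_0=\lceil K/\varepsilon^2\rceil+2$. We are done, since $\sum_{k>k_0}k^{-2}\le1/k_0$.
\qua

\begin{defn}
Put $K_0=6m^2+1$. A function $e\colon Z\times Z\to[0,\infty)$ is \emph{$L$-Euclidean} if every $A\subseteq Z$ of diameter at most $L$ has a \emph{chart} $\theta\colon A\to\RRR^m$ with $\big|e(x,y)-|\theta x-\theta y|\big|\le K_0$ for all $x,y\in A$.
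\end{defn}

\begin{prop}\label{flat}
Let $L\ge R$. Then $Z$ is the disjoint union of $m$ subsets $Z'$, each with a map $b\colon Z'\to X$ and an $L$-Euclidean function $e$, such that $d(bx,x)\le L^{34^m}$ and
$$e(x,y)\le K(d(x,y)+1),\qquad d(bx,by)\le R^2(e(x,y)+1)\qquad\text{if }d(x,y)\le L.$$
\end{prop}

The proof takes three steps. Put $L_m=L$ and, for $1\le j\le m$,
$$T_j=L_j^6,\qquad M_j=L_j^8,\qquad L_{j-1}=L_j^{34}.$$

\subsection*{Step 1: Making distance functions almost affine}

Let $f_0\colon Z\to X$ be the inclusion. For $j=1,\dots,m$ we construct a map $f_j\colon Z\to X$, an $\ell^2$-partition $\xi^j$, and two points $w_\omega^\pm\in X$ for each cell. These determine
$$\mu^j_x=\tfrac12\sum_{\omega,\pm}\xi^j_x(\omega)^2\delta_{w^\pm_\omega},\qquad
\Theta^j_x(z)=\Big(\tfrac1{\sqrt2}\,\xi^j_x(\omega)\,d(z,w_\omega^\pm)\Big)_{\omega,\pm}.$$
The Hilbert space valued map $\Theta^j_x$ is $1$-Lipschitz. Replacing $x$ by $y$ changes $\Theta^j_x(z)-\Theta^j_x(z')$ by at most $d(z,z')\|\xi^j_x-\xi^j_y\|$. Let $C_j(x)$ be the closed convex hull of $\{f_jy\mid y\in Z,\ d(x,y)\le L_j\}$. We will arrange the following.
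\begin{enumerate}
\item[(1)] If $d(x,y)\le2L_j$, then $\|\xi^j_x-\xi^j_y\|\le KL_j/M_j$ and $d(f_jx,f_jy)\le d(x,y)+j$.
\item[(2)] $d(f_jx,f_{j-1}x)\le T_j$ and $C_j(x)\cup\supp\mu^j_x\subseteq C_{j-1}(x)$.
\item[(3)] $\Theta^j_x$ is $\frac1R$-affine on $C_j(x)$.
\end{enumerate}

Assume that this has been done for all indices below $j$. Write $f=f_{j-1}$ and
$$e_j(x,y)=\Big(\sum_{i<j}\|\Theta^i_x(fx)-\Theta^i_x(fy)\|^2\Big)^{1/2}.$$
This function is $L_{j-1}$-Euclidean. To see this, let $\diam A\le L_{j-1}$ and $a\in A$. By (2) and (3), Lemma~\ref{findim} applies to $\bigoplus_{i<j}\Theta^i_a$ on $C_{j-1}(a)\supseteq f(A)$. Projection to the resulting subspace changes distances by at most $6m^2$. By (1), using $a$ instead of $x$ as the subscript changes $e_j(x,y)$ by at most $\sum_{i<j}KL_i^2/M_i\le1$. Also $e_j(x,y)\le m(d(x,y)+m)$ if $d(x,y)\le2L_{j-1}$.

Apply Lemma~\ref{propA} with $\varepsilon=M_j^{-2}$. The cells have diameter at most $L_j^{33}$, so each has a chart $\theta$. Let $\psi(a)=\prod_l\cos(\pi a_l/2)$ on $[-1,1]^m$ and $\psi=0$ elsewhere. Then $a\mapsto(\psi(a-t))_{t\in\ZZZ^m}$ is a $2$-Lipschitz map to unit vectors. Refine each cell by $x\mapsto(\psi(\theta x/M_j-t))_t$ and call the result $\xi^j$. By (\ref{refine}),
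\begin{equation}\label{xi}
\|\xi^j_x-\xi^j_y\|\le d(x,y)/M_j^2+2(e_j(x,y)+K_0)/M_j .
\end{equation}
This gives the first half of (1). Moreover,
\begin{equation}\label{cell}
e_j(x,y)\le KM_j\quad\text{ if $x$ and $y$ lie in a common cell of }\xi^j .
\end{equation}
Call a cell $A_\omega$ \emph{narrow} if $\diam f(A_\omega)\le RM_j$. In this case choose $w^+_\omega=w^-_\omega\in f(A_\omega)$. Otherwise choose $w^\pm_\omega\in f(A_\omega)$ at distance greater than $RM_j$. Put $F_x=\int d(\cdot,w)\,d\mu^j_x(w)$, and define $f_jx$ as the minimiser of
$$T_jF_x+d(\cdot,fx)^2.$$

By (G2), $d(f_jx,fx)\le T_j$. Projection onto the closed convex hull of $\{fy\mid d(x,y)\le L_j^{33}\}$ does not increase the minimised function, so $f_jx$ lies in this hull. This gives (2).

Write $z_y=f_jy$ and $p_y=fy$. The function $F_x-F_y$ is $2\|\xi^j_x-\xi^j_y\|$-Lipschitz. Add the inequalities (G2) for $x$ and $y$ and use (G3). We get
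$$2d(z_x,z_y)^2\le2T_j\|\xi^j_x-\xi^j_y\|\,d(z_x,z_y)+2d(z_x,z_y)\,d(p_x,p_y).$$
Since $KT_jL_j/M_j\le1$, this completes (1). In particular $\diam C_j(x)\le3L_j$.

For (3), first let $q\prec\nu=\sum t_y\delta_{z_y}$, where $d(x,y)\le L_j$ for all $y$ in the sum. Minimality of $z_y$ and convexity of $d(\cdot,p_y)^2$ give
$$T_j\sum_yt_y\big(F_y(z_y)-F_y(q)\big)\le\sum_{y,y'}t_yt_{y'}\big(d(z_{y'},p_y)^2-d(z_y,p_y)^2\big)\le9L_j^2 .$$
In the last step we symmetrised and used (G3). Replacing $F_y$ by $F_x$, we obtain
$$\int F_x\,d\nu-F_x(q)\le9L_j^2/T_j+KL_j^2/M_j\le KL_j^{-4}.$$
The same bound holds for every measure $\nu$ on $C_j(x)$ and every $q\prec\nu$. Indeed, replace each atom $q_i$ of $\nu$ by a measure $\nu_i\succ q_i$ of the special form; this preserves $q\prec\nu$ and does not decrease $\int F_x\,d\nu$. Now the function $w\mapsto\int d(z,w)\,d\nu(z)-d(q,w)$ has values in $[0,3L_j]$, and its $\mu^j_x$-integral is at most $KL_j^{-4}$. Its squared $L^2$-norm is therefore at most $KL_j^{-3}\le R^{-2}$. This is (3).

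\subsection*{Step 2: Narrow cells occur}

Let $Z_j$ be the set of $x\in Z$ for which the sum of $\xi^j_x(\omega)^2$ over the narrow cells is at least $\frac12$.

\begin{lemma}
$Z=Z_1\cup\dots\cup Z_m$.
\end{lemma}
\pf
Suppose that $x$ lies in none of these sets, and put $z=f_mx$. By (2), $d(z,f_{j-1}x)\le M_j$. Hence
$$W_j=\{w\in\supp\mu^j_x\mid d(z,w)\ge RM_j/3\}$$
has $\mu^j_x$-measure at least $\frac14$. By (\ref{cell}),
\begin{equation}\label{slope}
\|\Theta^i_x(w)-\Theta^i_x(z)\|\le KM_j\qquad\text{for }w\in W_j,\ i<j.
\end{equation}

Put $\ell=3\cdot2^m$ and $\eta=1/(16\ell)$. For $j=m,\dots,1$ we choose $w_j\in W_j$ and define $q_j\colon[0,\ell]^{m-j+1}\to X$, starting from the constant $q_{m+1}=z$. The point $q_j(\tau_j,\dots,\tau_m)$ is obtained by moving $q_{j+1}(\tau_{j+1},\dots,\tau_m)$ the distance $\tau_j$ towards $w_j$. These maps are $1$-Lipschitz in each variable.

To choose $w_j$, let $Q$ be the set of midpoints of pairs of points in the image of $q_{j+1}$. Each $q\in Q$ satisfies $q\prec\nu$ for a measure $\nu$ on $\{z,w_{j+1},\dots,w_m\}\subseteq C_j(x)$ which gives weight at most $4\ell/(RM_i)$ to $w_i$. By (3) and (\ref{slope}), $\|\Theta^j_x(q)-\Theta^j_x(z)\|\le K/R$. The set $Q$ has an $\frac\eta4$-net of at most $K$ points. Since $R$ is large, Chebyshev's inequality at the points of this net yields $w_j\in W_j$ with
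\begin{equation}\label{orth}
|d(q,w_j)-d(z,w_j)|\le\eta\qquad\text{for all }q\in Q.
\end{equation}

Let $q,q'$ be in the image of $q_{j+1}$, and let $q_\tau,q'_\tau$ be the points moved by $\tau\le\ell$ towards $w_j$. Let $c$ and $c_\tau$ be the midpoints of $[q,q']$ and $[q_\tau,q'_\tau]$. By (\ref{orth}) and convexity of $d(\cdot,w_j)$, we have $d(c,c_\tau)\ge\tau-2\eta$. On the other hand, (G2) and (G3) give
$$d(c,c_\tau)^2\le\tau^2-\tfrac14\big(d(q,q')-d(q_\tau,q'_\tau)\big)^2.$$
Thus $d(q,q')\le d(q_\tau,q'_\tau)+1$. Consequently, $d(q_\tau,q'_{\tau'})\le s$ implies first $|\tau-\tau'|\le s+1$, by (\ref{orth}), and then $d(q,q')\le2s+2$.

Apply this for $j=1,\dots,m$, starting with $s=1$. If two points of $[0,\ell]^m$ have $q_1$-images at distance at most $1$, then their $j$-th coordinates differ by at most $3\cdot2^{j-1}-1<\ell$. This contradicts Lemma~\ref{cube}.
\qua

\subsection*{Step 3: Taking barycentres}

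On $Z'=Z_j\setminus\bigcup_{i<j}Z_i$ put $e=e_j$. Let $bx$ be the barycentre of the normalisation of $\sum_{\omega\text{ narrow}}\xi^j_x(\omega)^2\delta_{w_\omega^+}$. Then $d(bx,x)\le L_j^{33}+\sum_iT_i\le L_0=L^{34^m}$. This measure is supported within $RM_j$ of $f_{j-1}x$. For $d(x,y)\le L$, (G4) and (\ref{xi}) therefore give
$$d(bx,by)\le12RM_j\|\xi^j_x-\xi^j_y\|\le R^2(e(x,y)+1).$$
Proposition~\ref{flat} is proved. \qua

\section{Finiteness of the asymptotic dimension}\label{secfin}

We first treat sets whose diameter is at most exponential in $R$. This restriction comes from the following selection lemma, a form of the binary search used for the interior point problem; compare \cite{BNSV}.

\begin{lemma}\label{select}
Let $a\colon Z\times\{0,\dots,2^R\}\to[0,1]$ be nondecreasing in the second variable, with increments at most $\frac1{24}$, and with $a(x,0)=0$ and $a(x,2^R)>\frac18$. Put $\gamma=1/(24R)$, and assume that $|a(x,t)-a(y,t)|\le\gamma$ whenever $d(x,y)\le R$. Then there is a function $t(x)$ with $|a(x,t(x))-\frac18|\le\frac1{24}$ which takes at most five values on each set of diameter at most $R$.
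\end{lemma}
\pf
Let $G_i$ be the set of multiples of $2^{R-i}$ in $[0,2^R]$. Let $i(x)\le R$ be the least $i$ for which some $t\in G_i$ satisfies $|a(x,t)-\frac18|\le i\gamma$. There are consecutive points $t^-<t^+$ of $G_{i(x)}$ with $a(x,t^-)\le\frac18<a(x,t^+)$. By monotonicity, one of them satisfies the inequality, and we call it $t(x)$.

Let $\diam E\le R$ and $i_0=\min_Ei(x)$. Then $i(x)\le i_0+1$ on $E$. If $i_0\le1$, then $t(E)\subseteq G_2$. Otherwise $|a(x,t)-\frac18|>\gamma$ for all $x\in E$ and $t\in G_{i_0-1}$, so the sign of $a(x,t)-\frac18$ does not depend on $x\in E$. Hence $t(E)$ lies in one interval between consecutive points of $G_{i_0-1}$, and it has at most five elements.
\qua

\begin{lemma}\label{marker}
Let $\sigma\ge R$, let $Z\subseteq X$ be finite, and let $b\colon Z\to X$ move points by at most $\Delta$. Assume that $\diam b(Z)\le2^R$ and that $d(bx,by)\le\sigma$ whenever $d(x,y)\le R$. Then $Z$ has a $(6m(m+1),R)$-sparse partition in which each class $U$ has one of the following properties.
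\begin{enumerate}
\item[(i)] $\diam U\le2(\sigma^{11}+\Delta+1)$.
\item[(ii)] For every $x\in U$ there is $y\in Z$ with $d(x,y)\le\sigma^{11}$ and $d(by,b(U))\ge\sigma$.
\end{enumerate}
\end{lemma}
\pf
Put $\Lambda=\sigma R^2$ and $\varepsilon=1/(R\Lambda)$. Apply Lemma~\ref{propA} with Lipschitz constant $\varepsilon/R$ and choose a point in each cell. We get measures $\mu_x$ on $Z$, supported within $\sigma^{11}$ of $x$, such that $\|\mu_x-\mu_{x'}\|_1\le2\varepsilon$ if $d(x,x')\le R$. Let $g_t$ be $b$ followed by the homothety of ratio $t/2^R$ about a fixed point of $b(Z)$. Define
$$d_t(y,y')=\min\{1,\,d(g_ty,g_ty')/\Lambda\},\qquad
\alpha_t(x,y)=\int d_t(y,\cdot)\,d\mu_x,\qquad a(x,t)=\int\alpha_t(x,\cdot)\,d\mu_x .$$
Moving $x$ by at most $R$ changes $\alpha_t$ by at most $\varepsilon$ and $a$ by at most $2\varepsilon$. The increments of $a$ in $t$ lie in $[0,2/\Lambda]$. We subdivide $Z$ three times.

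\emph{First subdivision.} One class is $Z^0=\{x\mid a(x,2^R)\le\frac18\}$, and there we put $t(x)=2^R$. Divide the rest according to the function $t(x)$ of Lemma~\ref{select}. This partition is $(6,R)$-sparse. Fix a class, let $t$ be its level, and write $g=g_t$. On this class $a(x,t)\le\frac16$.

\emph{Second subdivision.} The weights $\mu_x(y)\max\{0,\frac13-\alpha_t(x,y)\}$ have sum at least $\frac16$. Normalise them to a measure $\nu_x$ and put $c(x)=\bary g_*\nu_x$. If $d(x,x')\le R$, then $\|\nu_x-\nu_{x'}\|_1\le24\varepsilon$. For $y\in\supp\nu_x$ and $y'\in\supp\nu_{x'}$ we have
$$d_t(y,y')\le\alpha_t(x,y)+\alpha_t(x,y')<\tfrac23+\varepsilon<1,$$
so $d(gy,gy')<\Lambda$. By (G4), $d(c(x),c(x'))\le12/R\le\lambda/2$. Dividing according to the class of $\mathcal P$ which contains $c(x)$ is therefore $(m,R)$-sparse. The classes obtained in $Z^0$ satisfy (i), because there $g=b$ and $d(x,c(x))\le\sigma^{11}+\Delta$.

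\emph{Third subdivision.} Fix one of the remaining classes, and a point $c$ within distance $1$ of all its points $c(x)$. The points with $d(gx,c)\le\sigma R$ form the inner class. Divide the others according to the class of $\mathcal P$ containing $p(gx)$, where $p(w)$ is the point of $[c,w]$ at distance $4$ from $c$. On $\{d(\cdot,c)\ge\sigma R/2\}$ the map $p$ is $8/(\sigma R)$-Lipschitz. So this subdivision is $(m+1,R)$-sparse.

Let $U$ be one of the resulting classes, and suppose that (ii) fails at $x\in U$. Then $d(gy,g(U))<\sigma$ for all $y\in\supp\mu_x$. If $U$ is the inner class, this gives $a(x,t)\le2\sigma(R+1)/\Lambda<\frac1{12}$, contrary to the choice of $t$. Otherwise $d(p(gy),p(gx))\le2$, and hence
$$d(gy,p(gx))\le d(gy,c)-2\le d(gy,c(x))-1\qquad\text{for all }y\in\supp\mu_x .$$
This is impossible, since $c(x)$ is the barycentre of $g_*\nu_x$.
\qua

\begin{prop}\label{local}
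There are positive integers $N$ and $B$, depending only on $m$, such that every finite $Z\subseteq X$ with $\diam Z\le2^{R-1}$ has an $(N,R)$-sparse partition of mesh at most $R^B$.
\end{prop}
\pf
Put $J=3^m+1$, $\sigma_J=R^5$, $\sigma_j=\sigma_{j+1}^{14}$ and $L=\sigma_1^{14}$. It suffices to treat one of the sets $Z'$ of Proposition~\ref{flat}, with its $b$ and $e$. Lemma~\ref{marker} applies to all subsets of $Z'$, with $\Delta=L^{34^m}$ and any $\sigma\ge R^5$.

We subdivide in rounds $j=1,\dots,J$, starting with the single active class $Z'$. In round $j$, apply Lemma~\ref{marker} with $\sigma=\sigma_j$ to each active class $V$. The classes with property (i) are finished. For any other class $U$, put $Y=\{y\in V\mid d(by,b(U))\ge\sigma_j\}$ and
$$u_j(x)=\min\{e(x,y)+d(x,y)/\sigma_j\mid y\in Y,\ d(x,y)\le L/4\},\qquad x\in U.$$
By (ii), $u_j(x)\le\sigma_j^{12}$. So a minimiser $y$ satisfies
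\begin{equation}\label{size}
d(x,y)\le\sigma_j^{13},\qquad\sigma_j/R^2-1\le e(x,y)\le\sigma_j^{12}.
\end{equation}
If $x'\in U$ and $d(x,x')\le\sigma_j$, then $y$ is admissible for $x'$, and
\begin{equation}\label{oneside}
u_j(x')-u_j(x)\le e(x',y)-e(x,y)+1 .
\end{equation}
Using a chart, we bound the right hand side by $e(x,x')+3K_0+1$. For $d(x,x')\le R$ this is less than $R^2$. Hence dividing $U$ according to $\lfloor u_j/R^2\rfloor$ is $(2,R)$-sparse. The resulting classes are the active classes of the next round.

We claim that no class is active after round $J$. Suppose that $x$ lies in one, and let $y_j$ be a minimiser for $u_j(x)$. For $i>j$, the point $y_i$ lies in the same class as $x$ after round $j$, and $d(x,y_i)\le\sigma_j$. So (\ref{oneside}) gives $e(y_i,y_j)\ge e(x,y_j)-R^2-1$. Take a chart $\theta$ of $\{x,y_1,\dots,y_J\}$ and put $a_j=\theta y_j-\theta x$. Together with (\ref{size}) we obtain, for $i>j$,
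$$R^3/2\le|a_i|\le|a_j|/2,\qquad|a_i-a_j|\ge|a_j|-2R^2.$$
It follows that
$$\frac{\langle a_i,a_j\rangle}{|a_i|\,|a_j|}\le\frac{|a_i|}{2|a_j|}+\frac{2R^2}{|a_i|}\le\frac12 .$$
The $J$ unit vectors $a_j/|a_j|\in\RRR^m$ thus have mutual distances at least $1$. Comparing volumes, there are at most $3^m$ such vectors. This proves the claim. We may take $N=m(12m(m+1))^J$, and the bound in (i) is at most a fixed power of $R$.
\qua

\begin{prop}\label{global}
With $B'=(B+1)^N$, the space $X$ has an $(N,R)$-sparse partition of mesh at most $R^{B'}$ for every large $R$. The open $R/2$-neighbourhoods of the classes form a cover with multiplicity at most $N$, Lebesgue number at least $R/2$ and mesh at most $R^{B'}+R$.
\end{prop}
\pf
The equivalence relations on $X$ form a closed subset of $\{0,1\}^{X\times X}$, and our requirements are conditions on finite subsets. By compactness it is enough to treat a finite set $Z$. For $R\ge\diam Z$ one class suffices. So it is enough to deduce the claim for $R$ from the claim for $R^+=R^{B'}$.

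We use the following union argument. Let $A,A'\subseteq Z$ be disjoint. Suppose that $A$ has an $(N,R)$-sparse partition of mesh at most $r$, and that $A'$ has an $(N,2r+3R)$-sparse partition of mesh at most $r'$. Merge each class of $A$ which is within $R$ of $A'$ into one class of $A'$ within $R$ of it. The result has mesh at most $r'+2r+2R$, and it is $(N,R)$-sparse. Indeed, let $\diam E\le R$. If $E$ misses $A'$, it meets at most $N$ classes. Otherwise each class meeting $E$ contains a point of $A'$ within $r+R$ of $E$, so again there are at most $N$.

Take the partition of $Z$ for $R^+$ and put $s=R^+/(2N)$. For $0\le i\le N$ let $\mathcal A_i(x)$ be the set of classes meeting the closed ball of radius $is$ about $x$. These sets increase with $i$ and have between $1$ and $N$ elements. Let $Z_i$, $0\le i<N$, consist of the points for which $i$ is the first index with $\mathcal A_i(x)=\mathcal A_{i+1}(x)$. Two points of $Z_i$ at distance at most $s$ have the same $\mathcal A_i$. Hence $Z_i$ splits into pieces at mutual distance greater than $s$, each of diameter at most $(R^+)^{B'}+R^+\le2^{R-1}$.

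Put $R_i=R^{(B+1)^i}\le s$. Proposition~\ref{local}, applied to each piece, gives an $(N,R_i)$-sparse partition of $Z_i$ with mesh at most $R_i^B$. By the union argument and induction, $Z_0\cup\dots\cup Z_i$ has an $(N,R)$-sparse partition of mesh at most $2R_i^B$. Finally, $2R_{N-1}^B\le R^{B'}$.
\qua

\section{Lowering the multiplicity}\label{seclow}

\subsection*{Cochains at a scale}

A \emph{$j$-chain at scale $s$} on a metric space is a finite linear combination of $(j+1)$-tuples of diameter at most $s$, with the usual boundary operator. Cochains at scale $s$ are functions on these tuples with values in $\ZZZ$, $\RRR$ or $\RRR/\ZZZ$. The \emph{support} of a cochain is the set of entries of the tuples on which it is nonzero, and $\|\cdot\|$ is the supremum norm. A function $\chi$ multiplies a cochain $c$ through its value at the first entry, so $\delta(\chi c)=\delta\chi\cup c+\chi\,\delta c$.

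\begin{defn}
A metric space is \emph{acyclic in degree $j$} if there is a polynomial function $s\mapsto s'\ge s$ with the following property, for all $s\ge1$ and all three coefficient groups. Each $j$-cocycle $c$ at scale $s'$ with bounded support has a primitive $b$ at scale $s$ which is supported within $s'$ of $\supp c$, and which satisfies $\|b\|\le s'\|c\|$ if the coefficients are $\ZZZ$ or $\RRR$.
\end{defn}

We recall three standard constructions.

\emph{Cones.} Let $\Phi$ be an augmentation preserving chain map, defined on the chains of a subset $Y$ at scale $s$, such that all entries of $\Phi\tau$ lie within $r$ of $\tau$. Define $h\tau$ inductively as the cone from the first entry of $\tau$ over the cycle $\tau-\Phi\tau-h\partial\tau$. Then all entries of $h\tau$ lie within $r$ of $\tau$. Every cocycle $c$ at scale $s+2r$ on the $r$-neighbourhood of $Y$ satisfies
\begin{equation}\label{cone}
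c-\Phi^*c=\delta(h^*c)\qquad\text{on }Y.
\end{equation}
In degrees up to $j$, the $\ell^1$-norm of $h$ is at most a constant $C(j)$ times one plus that of $\Phi$.

\emph{Nerves.} Take a uniformly bounded cover of multiplicity at most $n+1$ with Lebesgue number greater than $s$. Send each point to a member containing its closed $s$-ball. This maps tuples to oriented simplices of the nerve, or to zero. Order the members, choose a point in each, and map oriented simplices back to signed increasing tuples. The composite is a chain map of norm at most $1$ which vanishes in degrees above $n$.

\emph{Prisms.} For two maps $g_0,g_1$ and a $j$-cocycle $c$ we have $g_1^*c-g_0^*c=\delta Pc$, where
$$Pc(x_0,\dots,x_{j-1})=\sum_i(-1)^ic(g_0x_0,\dots,g_0x_i,g_1x_i,\dots,g_1x_{j-1}).$$
Given a basepoint $o\in X$, write $|x|=d(o,x)$ and let $\varphi_t$ move points the distance $t$ towards $o$. With $g_0=\mathrm{id}$ and $g_1=\varphi_1$, a cocycle $c$ at scale $s+1$ satisfies, at scale $s$,
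\begin{equation}\label{flow}
\varphi_t^*c-c=\delta\sum_{u=0}^{t-1}\varphi_u^*Pc\qquad(t\in\mathbb N).
\end{equation}

\begin{lemma}\label{acyclic}
If $X$ satisfies (b) or (c) of Theorem~\ref{main}, then $X$ is acyclic in all degrees $j>n$. The degree of the polynomial depends only on $j$.
\end{lemma}
\pf
Define barycentric subdivision of tuples by $\mathrm{Sd}\,\tau=(\bary\tau)*\mathrm{Sd}\,\partial\tau$, where $\bary\tau$ is the barycentre of the uniform measure on the entries. This chain map stays in convex hulls. In degrees up to $j$ it has norm at most $(j+1)!$, and by (G4) it shrinks diameters by the factor $j/(j+1)$. So a power of $\mathrm{Sd}$, with norm polynomial in $s$, takes scale $s$ below any fixed Lebesgue number. Under (b), compose this power with the nerve map and apply (\ref{cone}).

Assume (c), with basepoint $o$, and let $Y=\{t\le|x|\le t+w\}$. Take the largest $k$ with $k\rho\le\max\{t-s,0\}$. Subdivide, project radially to $S_{k\rho}(o)$, and apply the nerve map of this sphere. The composite vanishes in degrees $\ge n$. By (\ref{cone}), cocycles of degree $\ge n$ have primitives on $Y$, with all bounds polynomial in $s+w$ and independent of $t$.

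Let $\chi_k$ be the characteristic function of $\{|x|\ge ks\}$, and put $Y_k=\{(k-1)s\le|x|\le(k+2)s\}$. Given a cocycle $c$ of degree $j>n$, choose primitives $b_k$ on a neighbourhood of $Y_k\cup Y_{k+1}$. Take the neighbourhood and the scale so large that the cocycle $b_k-b_{k-1}$, of degree $j-1\ge n$, has a primitive $a_k$ on $Y_k$ at scale $s$. Then
$$\sum_{k\ge0}(\chi_k-\chi_{k+1})\,b_k+\sum_{k\ge1}\delta\chi_k\cup a_k$$
is a primitive of $c$ at scale $s$. On each tuple at most two terms of this expression are nonzero, so it has the required bounds.
\qua

The norms of these primitives grow with the scale. The next lemma will allow us to remove this growth.

\begin{lemma}\label{spread}
Let $X$ be unbounded and acyclic in degree $j+1\ge2$. There is a polynomial function $s\mapsto s''\ge s$ with the following property. Each $\RRR/\ZZZ$-valued $j$-cocycle $\beta$ at scale $s''$ with bounded support can be written at scale $s$ as
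$$\beta=(\alpha\bmod\ZZZ)+\delta\gamma ,$$
where $\alpha$ is a real cocycle with $\|\alpha\|\le1$, and $\alpha$ and $\gamma$ are supported within $s''$ of $\supp\beta$.
\end{lemma}
\pf
Put $s_1=(s+1)'$, $s_2=(s_1+1)'$ and $C_1=1+(j+2)s_1$. Let $T$ be the least integer above $10s_2+(4s_1+1)C_1$. Choose $o$ at distance at least $3T$ from $\supp\beta$, and let $\chi_k$ be the characteristic function of $\{|x|\ge kT\}$.

First we split $\beta$. At scale $s_2$, the cocycle $\delta(\chi_k\beta)$ is supported within $s_2$ of $S_{kT}(o)$. Let $\gamma_k$ be a primitive at scale $s_1+1$ given by acyclicity. Then
$$\beta_k=(\chi_k\beta-\gamma_k)-(\chi_{k+1}\beta-\gamma_{k+1})$$
is a cocycle supported in $\{kT-2s_2\le|x|\le(k+1)T+2s_2\}$ and within $2s_2$ of $\supp\beta$. Only finitely many $\beta_k$ are nonzero, none has $o$ in its support, and their sum is $\beta$.

Next we push $\beta_k$ to a sphere. The sum $E_k=-\sum_{u\ge0}\varphi_u^*P\beta_k$ is finite on each tuple, and $\delta E_k=\beta_k$ at scale $s_1$ by (\ref{flow}). The cocycle
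$$\beta_k'=\delta(\chi_{k+2}E_k)=\beta_k-\delta\big((1-\chi_{k+2})E_k\big)$$
is supported within $s_1$ of $S_{(k+2)T}(o)$. The cochain $(1-\chi_{k+2})E_k$ is supported within $4T$ of $\supp\beta$.

Lift $\beta'_k$ to a cochain with values in $[0,1)$. Its coboundary is an integral cocycle of norm at most $j+2$. Subtracting an integral primitive given by acyclicity, we get a real cocycle $\alpha_k$ at scale $s+1$ which lifts $\beta_k'$. It satisfies $\|\alpha_k\|\le C_1$ and is supported within $2s_1$ of $S_{(k+2)T}(o)$. Finally, put
$$\alpha=\frac1T\sum_k\sum_{t=0}^{T-1}\varphi_t^*\alpha_k .$$
The integers $(k+2)T+t$ are distinct, so at most $4s_1+1$ terms are nonzero on any tuple. Hence $\|\alpha\|\le1$. By (\ref{flow}), $\alpha-\sum\alpha_k$ is a real coboundary. All cochains contributing to $\alpha$ and $\gamma$ are supported within $s''=10T$ of $\supp\beta$.
\qua

\subsection*{Removing the top simplices}

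A cover of multiplicity at most $N+1$ and Lebesgue number $L$ gives a partition of unity $\pi\colon Y\to\ell^1(V)$ with Lipschitz constant $C(N)/L$. Conversely, if such a $\pi$ is $\varepsilon$-Lipschitz, the sets $\{\pi_v>0\}$ form a cover with Lebesgue number at least $1/((N+1)\varepsilon)$. The multiplicity, mesh and nerve of $\pi$ are those of this cover.

Let $\pi$ be $\varepsilon$-Lipschitz with multiplicity at most $N+1$ and finite mesh. Let $p(x)$ be a vertex at which $\pi(x)$ is maximal. Let $q(x)$ be the normalisation of $(\max\{0,\pi_v(x)-\frac1{2N+2}\})_v$. The map $q$ is $4\varepsilon$-Lipschitz. For an $N$-simplex $\sigma=(v_0,\dots,v_N)$ of the nerve, put
$$O_\sigma=\{\pi_v>0\text{ for all }v\in\sigma\},\qquad O'_\sigma=\{\pi_v\ge\tfrac1{4N+4}\text{ for all }v\in\sigma\}.$$
The sets $O_\sigma$ are disjoint, and $p$ and $q$ map $O_\sigma$ into $\sigma$. For probability vectors $y_i$ put $D_\sigma(y_0,\dots,y_N)=\det(y_i(v_l))$. On tuples in $\sigma$ this is the signed volume, and hence a cocycle.

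Suppose that $\varepsilon t\le1/(40(N+1))$. Consider a tuple $(x_i)$ at scale $t$, and let each $y_i$ be $p(x_i)$ or $q(x_i)$. If $D_\sigma(y_0,\dots,y_N)\ne0$, then each $v\in\sigma$ has $\pi_v(x_i)\ge\frac1{2N+2}$ for some $i$. So the $9t$-neighbourhood of the tuple lies in $O'_\sigma$. It follows that $c_\sigma=p^*D_\sigma$ and $c'_\sigma=q^*D_\sigma$ are cocycles at scale $t$, and the prism formula gives
\begin{equation}\label{volume}
c_\sigma=c'_\sigma+\delta b^0,\qquad\|b^0\|\le N,\qquad\|c'_\sigma\|\le(4\varepsilon t)^N .
\end{equation}
The $9t$-neighbourhoods of the supports of these three cochains lie in $O'_\sigma$.

\begin{lemma}\label{obstruct}
Let $N\ge1$. Let $\pi^1$ and $\pi$ be partitions of unity on a metric space $Y$ with multiplicity at most $N+1$, meshes $r_1,r$ and Lipschitz constants $\varepsilon_1,\varepsilon$. Let $s\ge2r_1$ and $\varepsilon s<1/(4N+4)$. Assume that each $c_\sigma$ has an integral primitive $b_\sigma$ at scale $s$, supported in $O'_\sigma$, with $\|b_\sigma\|\le H$. Then $Y$ has a partition of unity with multiplicity at most $N$, mesh at most $r+2r_1$ and Lipschitz constant at most $C(N,H)\varepsilon_1$.
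\end{lemma}
\pf
Let $\mathcal K_1$ and $\mathcal K$ be the nerves. Order the vertices $u$ of $\mathcal K_1$ and choose points $x_u$ with $\pi^1_u(x_u)>0$. Simplices of $\mathcal K_1$ thereby become tuples at scale $s$, and $u\mapsto p(x_u)$ is a simplicial map $p\colon\mathcal K_1\to\mathcal K$. Call a simplex of $\mathcal K_1$ \emph{critical for $\sigma$} if it is mapped onto $\sigma$, or if $b_\sigma$ is nonzero on one of its $(N-1)$-faces. All its points $x_u$ then lie in $O_\sigma$. So $\sigma$ is unique, and $p$ maps the simplex into $\sigma$.

We change $p$ on the critical simplices to a map $g$ into the $(N-1)$-skeleton of $\mathcal K$. Let $N\ge2$. On a critical $(N-1)$-simplex $\tau$, keep the boundary values and change the map $\tau\to\partial\sigma$ by $-b_\sigma(\tau)\in\pi_{N-1}(\partial\sigma)=\ZZZ$. On the boundary of a critical $N$-simplex the new map to $\partial\sigma$ has degree $c_\sigma-\delta b_\sigma=0$, so it extends over the simplex. Only finitely many patterns occur, so we can take all these maps from a finite list of Lipschitz maps.

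For $N=1$ and $x_u\in O_\sigma$, put $g(u)=v_1$ if $p(x_u)(v_1)-b_\sigma(u)\ge1$, and $g(u)=v_0$ otherwise. The two ends of each edge then have the same image.

Thus $g$ is $C(N,H)$-Lipschitz on each simplex. It is Lipschitz for the $\ell^1$-metric with twice this constant, as one sees by passing from $y$ to $y'$ through the normalisation of $\min\{y,y'\}$. If the $v$-coordinate of $g(\pi^1x)$ is positive, then $\pi_v(x_u)>0$ for some $u$ with $\pi^1_u(x)>0$. So $g\circ\pi^1$ has mesh at most $r+2r_1$.
\qua

\begin{prop}\label{lower}
Let $n\ge1$. If $X$ has a good cover and is acyclic in all degrees above $n$, then for every $L\ge1$ it has a cover with multiplicity at most $n+1$, Lebesgue number at least $L$ and mesh polynomial in $L$.
\end{prop}
\pf
We may assume that $X$ is unbounded. By Proposition~\ref{global}, the statement holds with some multiplicity $N+1$. We show that $N+1$ can be replaced by $N$ as long as $N>n$.

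Choose $\pi^1$ with a prescribed Lipschitz constant $\varepsilon_1$, and put $s=2r_1+1$. Let $s_1=s''$ be given by Lemma~\ref{spread} for $j=N-1$, and let $t=s_1'$ be given by acyclicity in degree $N$. Choose $\pi$ with $\varepsilon=1/(40(N+1)t^2)$.

By (\ref{volume}), $\|c'_\sigma\|\le1/t$. So $c'_\sigma$ has a real primitive $b^1$ at scale $s_1$ with $\|b^1\|\le1$. Then $b^0+b^1$ is a primitive of the integral cocycle $c_\sigma$, so it is a cocycle modulo $\ZZZ$. Write it modulo $\ZZZ$ as $\alpha+\delta\gamma$, using Lemma~\ref{spread}, and lift $\gamma$ to $\tilde\gamma$ with values in $[0,1)$. Then
$$b_\sigma=b^0+b^1-\alpha-\delta\tilde\gamma$$
is an integral primitive of $c_\sigma$ at scale $s$, supported in $O'_\sigma$, with $\|b_\sigma\|\le2N+2$. This bound does not depend on $\varepsilon_1$. Hence Lemma~\ref{obstruct} gives multiplicity at most $N$ and Lipschitz constant $C(N)\varepsilon_1$. All scales used are polynomial in $1/\varepsilon_1$.
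\qua

\section{Proof of Theorem~\ref{main}}

The implications (d)$\Rightarrow$(a)$\Rightarrow$(b) are clear. Lemma~\ref{acyclic} and Proposition~\ref{lower} give (b)$\Rightarrow$(d). The exponent depends only on $n$, since this is true of the number of steps and of the degree of each polynomial involved.

Assume (c). For $k\ge1$, pull the cover of $S_{k\rho}(o)$ back radially to $\{k\rho<|x|<(k+2)\rho\}$, and add the ball $\{|x|<2\rho\}$. This is a good cover of multiplicity at most $2n$. Lemma~\ref{acyclic} and Proposition~\ref{lower} now give (a).

It remains to deduce (c), about an arbitrary point $o$, from (d). By the nerve construction and (\ref{cone}), all subsets of $X$ are acyclic in degree $n+1$, with one function $s\mapsto s'$. Fix a Lipschitz partition of unity $\pi^1$ on $X$ with multiplicity at most $n+1$ and finite mesh $r_1$. Put
$$s=2r_1+1,\qquad s_1=(s+1)',\qquad w=\lceil10s_1\rceil,\qquad t=s_1+2w.$$
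Fix also $\pi$, with multiplicity at most $n+1$, finite mesh and $\varepsilon=1/(40(n+1)t)$. Spheres of radius at most $w$ are covered by one set. Let $S$ be a sphere about $o$ of radius $a>w$. Restrict $\pi^1$ and $\pi$ to $S$, and consider a cocycle $c_\sigma$ on $S$, with $N=n$.

Put $W=\bigcup_{u=0}^w\varphi_u(S)$, and choose a retraction $f\colon W\to S$ which moves points by at most $w$. Let $\chi$ be the characteristic function of $\{|x|\ge a-w/2\}$. The $(n+1)$-cocycle $\delta(\chi f^*c_\sigma)$ at scale $s_1$ has an integral primitive $\gamma$ on $W$ at scale $s+1$. We have $\|\gamma\|\le s_1$, and $\gamma$ is supported in $\{\,||x|-a+w/2|\le2s_1\}$. The cocycle $c=\chi f^*c_\sigma-\gamma$ therefore equals $c_\sigma$ on $S$ and vanishes on $\varphi_w(S)$. By (\ref{flow}), $-\sum_{u<w}\varphi_u^*Pc$ is an integral primitive of $c_\sigma$ on $S$ at scale $s$. Its norm is at most $wn(1+s_1)$, and it is supported within $9t$ of $\supp c_\sigma$, hence in $O'_\sigma$. Lemma~\ref{obstruct} gives a cover of $S$ with multiplicity at most $n$, and with bounds on mesh and Lebesgue number which do not depend on $a$.
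\qua

\section{Complexes and triangulations of bounded distortion}

Following \cite{Gr}, a \emph{triangulation of bounded distortion} is a homeomorphism from a simplicial complex with regular unit simplices which is bi-Lipschitz on each simplex, with uniform constants. Local finiteness is not required. For $\CAT(\kappa)$-spaces with $\kappa<0$ and such a triangulation of dimension $n$, Section~6.3 of \cite{Gr} proves $\asdim X\le n+1$. It names the bound $n$ as the goal, and reaches it under the extra assumption of a radial structure. Neither this assumption nor $\kappa<0$ is needed.

\begin{cor}
A $\CAT(0)$-space with a triangulation of bounded distortion of dimension $n$ has asymptotic dimension at most $n$. The same holds for every $n$-dimensional $\CAT(0)$ polyhedral complex with finitely many isometry types of cells.
\end{cor}
\pf
In the first case the open stars form a good cover of multiplicity at most $n+1$, by Proposition~6.14 of \cite{Gr}. In the second case, the barycentric coordinates of the barycentric subdivision are uniformly Lipschitz on the cells, and hence for the length metric. So the open stars again form such a cover. Apply Theorem~\ref{main}; the case $n=0$ is trivial.
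\qua

\begin{rem}
Suppose that the open balls of radius $2$ about a maximal $1$-separated subset have bounded multiplicity. They then form a good cover. This applies to proper cocompact $\CAT(0)$-spaces, so $\CAT(0)$-groups have finite asymptotic dimension.
\end{rem}

\section{Hadamard manifolds}

The equality $\asdim X=\dim X$ holds for Hadamard manifolds with pinched negative curvature \cite[Theorem~6.20]{Gr}, \cite{LS}, and for all Hadamard $3$-manifolds \cite{JL}. We can now give a necessary and sufficient condition.

\begin{thm}\label{hadamard}
Let $X$ be a complete, simply connected Riemannian manifold of dimension $n\ge1$ with nonpositive sectional curvature. If $X$ has a good cover, of whatever multiplicity, then $\asdim X=n$. Otherwise $\asdim X=\infty$.
\end{thm}
\pf
The second statement is clear. For the lower bound we argue as in \cite{Gr}. Homotheties turn an open cover of finite mesh into open covers of the same multiplicity and arbitrarily small mesh, and these have multiplicity at least $n+1$. By Proposition~\ref{lower}, it remains to show that a good cover makes $X$ acyclic in each degree $j>n$. For a tuple $\tau=(x_i)$ at scale $s$, let $\Sigma_\tau$ be the singular simplex $(t_i)\mapsto\bary\sum t_i\delta_{x_i}$. It is $s$-Lipschitz by (G4). Below, $C$ denotes constants independent of $s$.

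\emph{Real coefficients.} The good cover gives a locally finite Lipschitz partition of unity $(\psi_v)$ with finite multiplicity and mesh. Choose points $x_v$ with $\psi_v(x_v)>0$, and put
$$\Phi_\RRR\tau=\sum_{v_0,\dots,v_j}\Big(\int_{\Sigma_\tau}\psi_{v_0}\,d\psi_{v_1}\wedge\dots\wedge d\psi_{v_j}\Big)(x_{v_0},\dots,x_{v_j}).$$
By Stokes' theorem this is a chain map. Its norm is at most $Cs^j$, and it vanishes for $j>n$. So (\ref{cone}) gives real primitives with the required bounds.

\emph{Primitives without norm bounds.} Take a smooth triangulation $\mathcal T$ of $X$ with mesh at most $1/(j+2)$. Neighbourhoods of convex sets are convex, hence contractible. By induction on the degree, up to $j$, there is thus an integral chain map $\Phi_\ZZZ$ to the simplicial chains of $\mathcal T$ with $\Phi_\ZZZ\tau$ within distance $1$ of the convex hull of $\tau$. Order the vertices and regard simplices as tuples. Then (\ref{cone}) gives primitives with the required supports for all coefficients. This settles the case of $\RRR/\ZZZ$.

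\emph{Integral coefficients.} Let $c\ne0$ be a bounded integral $j$-cocycle with bounded support. Take a real primitive $b^1$ with controlled norm and an integral primitive $b^2$, both at scale $10s$. Then $\alpha=b^2-b^1$ is a real $(j-1)$-cocycle. We write $\equiv$ for equality at scale $s$ up to the coboundary of a real cochain supported within $Cs$ of $\supp\alpha$. By (\ref{cone}), $\alpha\equiv\Phi_\ZZZ^*\alpha$. If $j-1>n$, this says $\alpha\equiv0$.

Let $j-1=n$, and orient $X$. Choose a maximal $2$-separated set $\{p_i\}$ in $\supp\alpha$, and positively oriented $n$-simplices $e_i\ni p_i$ of $\mathcal T$. Balls are connected manifolds. So a simplicial $n$-cochain supported near $p_i$ is cohomologous, near $p_i$, to the dual cochain $e_i^*$ times the sum of its values on the positively oriented simplices. Hence $\alpha\equiv\sum m_iz_i$, with real numbers $m_i$ and integral cocycles $z_i=\Phi_\ZZZ^*e_i^*$.

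Unit balls in $X$ have at least the Euclidean volume. So there are $n$-forms $\vartheta_i$ with integral $1$ and norm at most $C$, supported in the disjoint open unit balls about the $p_i$. Put $\alpha_i(\tau)=\int_{\Sigma_\tau}\vartheta_i$. This is a cocycle. Its values on the positively oriented simplices of $\mathcal T$ add up to $1$, because the straightening of $\mathcal T$ is a proper map of degree one. Thus $\alpha_i\equiv z_i$. Put $z=\sum\lfloor m_i\rfloor z_i$ and $\alpha^0=\sum(m_i-\lfloor m_i\rfloor)\alpha_i$. Then $\|\alpha^0\|\le Cs^n$, since the forms have disjoint supports. If $j-1>n$, put $z=\alpha^0=0$.

In both cases $\alpha=z+\alpha^0+\delta a$ with a real cochain $a$ supported within $Cs$ of $\supp\alpha$. Therefore
$$b^2-z-\delta\lfloor a\rfloor=b^1+\alpha^0+\delta(a-\lfloor a\rfloor)$$
is an integral primitive of $c$. As $\|c\|\ge1$, its norm is at most $\|c\|$ times a polynomial in $s$.
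\qua

By volume comparison, any lower curvature bound provides a good cover. So the pinched case of \cite{Gr} is contained in Theorem~\ref{hadamard}. The last part of the proof uses that $X$ is a manifold, and we do not settle the following.

\begin{question}
Does $\asdim X\le\dim X$ hold for every $\CAT(0)$-space of finite asymptotic dimension?
\end{question}

\begin{thebibliography}{BCGO}
\bibitem[AB]{AB} S. Adams and W. Ballmann, \emph{Amenable isometry groups of Hadamard spaces}, Math. Ann. 312 (1998), 183--195.
\bibitem[BCGO]{BCGO} M. Blufstein, V. Chepoi, H. Gui and D. Osajda, \emph{Assouad--Nagata dimension of systolic complexes with almost flat intervals}, arXiv:2611.05763.
\bibitem[BD]{BD} G. Bell and A. Dranishnikov, \emph{On asymptotic dimension of groups}, Algebr. Geom. Topol. 1 (2001), 57--71.
\bibitem[BH]{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.
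\bibitem[BNSV]{BNSV} M. Bun, K. Nissim, U. Stemmer and S. Vadhan, \emph{Differentially private release and learning of threshold functions}, FOCS 2015.
\bibitem[Dr]{Dr} A. Dranishnikov, \emph{Cohomological approach to asymptotic dimension}, arXiv:math/0608215.
\bibitem[DS]{DS} J. Dymara and T. Schick, \emph{Buildings have finite asymptotic dimension}, arXiv:math/0703199.
\bibitem[Gr]{Gr} B. Grave, \emph{Coarse geometry and asymptotic dimension}, dissertation, G\"ottingen, arXiv:math/0601744.
\bibitem[JL]{JL} M. J{\o}rgensen and U. Lang, \emph{Geodesic spaces of low Nagata dimension}, arXiv:2004.10576.
\bibitem[Ko]{Ko} T. Kondo, \emph{$\CAT(0)$ spaces and expanders}, Math. Z. 271 (2012), 343--355.
\bibitem[KPR]{KPR} P. Klein, S. Plotkin and S. Rao, \emph{Excluded minors, network decomposition, and multicommodity flow}, STOC 1993.
\bibitem[LIH]{PA} \emph{Linear isoperimetric inequalities in cocompact Hadamard spaces}, arXiv:2612.22848.
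\bibitem[LS]{LS} U. Lang and T. Schlichenmaier, \emph{Nagata dimension, quasisymmetric embeddings, and Lipschitz extensions}, Int. Math. Res. Not. (2005), 3625--3655.
\bibitem[PS]{PS} P. Papasoglu and E. Swenson, \emph{Asymptotic dimension of 3-dimensional $\CAT(0)$ manifolds}, arXiv:2609.01819.
\bibitem[Sta]{Sta} S. Stadler, \emph{$\CAT(0)$ spaces without linear filling at the asymptotic rank}, arXiv:2609.33633.
\bibitem[Stu]{Stu} K.-T. Sturm, \emph{Probability measures on metric spaces of nonpositive curvature}, Contemp. Math. 338 (2003), 357--390.
\bibitem[Wr]{Wr} N. Wright, \emph{Finite asymptotic dimension for $\CAT(0)$ cube complexes}, arXiv:1004.4172.
\end{thebibliography}

\end{document}
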